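\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Res}{Theorem}
\newtheorem{Lemme}{Lemma}[section]
\newtheorem{Prop}[Lemme]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Lemme]{Definition}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ba}{\mathbf a}
\newcommand{\bA}{\mathbb A}
\title{The Isoperimetric Profile of Symmetric Spaces of Rank Two and Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\subsection{The isoperimetric problem in symmetric spaces, known cases}

\begin{Def}
The \emph{isoperimetric profile} $I_X(v)$ of a Riemannian manifold $X$ is the infimum of the perimeters of the sets of volume $v$. A set attaining it is an \emph{isoperimetric region}. Sets that differ by a null set are identified.
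\end{Def}

Let $X=G/K$ be a symmetric space of noncompact type, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point $o$. The following is known.
\begin{enumerate}
\item In real hyperbolic space the isoperimetric regions are the geodesic balls. Kalaj \cite{Ka} has recently extended this to all spaces of rank one.
\item In products of Euclidean and real hyperbolic spaces there are reflections in hypersurfaces, which force rotational symmetry. See W.-T. Hsiang and W.-Y. Hsiang \cite{HH}.
\item For \emph{small} volumes, a homogeneous space has isoperimetric regions that are invariant under the stabilizer of a point. This is an unpublished theorem of Kleiner. Nardulli \cite{Na} obtains this symmetry from the uniqueness of pseudo-balls.
\item The generalized Cartan--Hadamard inequality has been established in \cite{OA,ADNR}. In rank at least two it gives only the Euclidean lower bound for $I_X$.
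\end{enumerate}
The problem in higher rank was taken up by W.-Y. Hsiang \cite{Hs}, who studied $K$-invariant hypersurfaces of constant mean curvature through the orbit space. The central question is whether these solve the isoperimetric problem for \emph{all} volumes, and whether the solution is unique. An irreducible space of rank at least two has no reflections in hypersurfaces, and its geodesic spheres do not have constant mean curvature. We have found no such space in the literature for which the question is answered.

\subsection{Results}

We answer it for all but finitely many irreducible spaces of rank two.

\begin{Res}\label{T1}
There is an absolute constant $n_0$ with the following property. Let $X$ be an irreducible symmetric space of noncompact type, of rank two and of dimension $n\ge n_0$. Then for every $v>0$ the isoperimetric region of volume $v$ is unique up to the action of $G$. After a translation it is a $K$-invariant, smooth, strictly convex ball. As $v$ varies, the boundaries of these balls foliate $X\setminus\{o\}$.
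\end{Res}

The spaces concerned form three infinite families, those of the groups
$$SO_0(2,j),\qquad SU(2,j),\qquad Sp(2,j)$$
with $j$ large. The first family consists of the Lie balls. We have not computed $n_0$. The finitely many remaining spaces of rank two, and the spaces of higher rank, are not treated. From now on $X$ is as in Theorem \ref{T1}.

The proof has two parts:
\begin{enumerate}
\item the construction of a foliation by spheres of constant mean curvature, with estimates that are uniform in the volume and in the dimension;
\item the proof that every stable hypersurface is a leaf of a translate of this foliation.
\end{enumerate}

\subsection{Invariant bubbles}

The mean curvature is the sum of the principal curvatures, and $h$ denotes the volume entropy of $X$.

\begin{Def}
An \emph{invariant bubble} is a compact, convex, $K$-invariant domain whose boundary is smooth, has positive definite second fundamental form, and has constant mean curvature.
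\end{Def}

\begin{Res}\label{T2}
An invariant bubble of mean curvature $H$ exists if and only if $H>h$, and it is then unique. Call it $B_H$. The spheres $\partial B_H$ form a smooth foliation of $X\setminus\{o\}$, and they move outward as $H$ decreases.
\end{Res}

The study of such hypersurfaces by an ordinary differential equation goes back to \cite{HH,Hs}. What we need, beyond existence, is the foliation property and the estimates of Proposition \ref{est}.

\subsection{Stability and geometric measure theory}

Let $\Sigma$ be a hypersurface of constant mean curvature, with unit normal $\nu$ and shape operator $A=\nabla\nu$. It is \emph{stable} if
$$Q(u):=\int_\Sigma|\nabla u|^2-\big(|A|^2+\mathrm{Ric}(\nu,\nu)\big)u^2\ge0$$
for all $u\in C_c^\infty(\Sigma)$ of mean zero \cite{BCE}. We use the following standard facts; see \cite{Ri,Mo} and, for the cutoff functions, \cite{MR}.

\begin{Prop}\label{gmt}
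In $X$, isoperimetric regions exist for every volume and are bounded. The boundary of such a region is the closure of a smooth stable hypersurface $\Sigma$ of constant mean curvature. The area of $\Sigma$ in balls of radius $r$ is $O(r^{n-1})$. There are $\eta_i\in C_c^\infty(\Sigma)$ with $0\le\eta_i\le1$, $\eta_i\to1$ pointwise and $\int_\Sigma|\nabla\eta_i|^2\to0$.
\end{Prop}

\begin{Res}\label{T3}
Every isoperimetric region of $X$ is a translate of some $B_H$. Every closed, connected, two-sided, immersed stable hypersurface of constant mean curvature is a translate of some $\partial B_H$.
\end{Res}

The proof chooses a center as in Hersch \cite{Her}, and sums second variations over a basis of Killing fields, in the spirit of Lawson and Simons \cite{LS}. Kalaj's argument in rank one also combines a center with a trace of second variations, and it relies on explicit formulas for geodesic spheres. Here the candidates are not explicit and their principal curvatures are not constant. We replace the formulas by a divergence identity that holds for any foliation by hypersurfaces of constant mean curvature. Its error term is absorbed by a weighted tilt estimate, of the type used by Schoen and Simon \cite{SS}.

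\subsection{Expansion of the profile at infinity}

Let $2\rho$ be the sum of the positive roots with their multiplicities, so that $h=|2\rho|$. Let $\tau$ be the sum of the tangents of the two angles that $\rho$ makes with the walls of the Weyl chamber.

\begin{Res}\label{T4}
The profile $I_X$ is smooth and strictly concave on $(0,\infty)$, and
$$I_X(v)=hv\Big(1+\frac{2\pi^2+o(1)}{\tau^2\log^2v}\Big)\qquad\text{as }v\to\infty .$$
\end{Res}

\subsection{Plan}
\begin{enumerate}
\item Section 1 proves Theorem \ref{T2} and the estimates on the foliation.
\item Section 2 proves Theorem \ref{T3}.
\item Section 3 deduces Theorems \ref{T1} and \ref{T4}.
\end{enumerate}

\section{Construction of the invariant bubbles}

\subsection{Polar coordinates}

We refer to \cite{He} for the structure of symmetric spaces. By the classification, if $n>32$ then $X$ belongs to one of the three families above. Put $d=1,2,4$ respectively, and
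$$m=d(j-1)-1,\qquad\text{so that } n=2(m+d+1).$$
We write $f\lesssim g$ for an inequality up to an \emph{absolute} constant, and use $O(\cdot)$ and $\asymp$ in the same sense. We assume throughout that $m$ exceeds a large absolute constant.

After scaling the metric, a maximal flat through $o$ is the Euclidean plane, with Weyl chamber $\{x_1>x_2>0\}$. The positive roots $\gamma$ and their multiplicities $m_\gamma$ are
$$x_\pm=x_1\pm x_2:\ d,\qquad x_1,\,x_2:\ d(j-2),\qquad 2x_1,\,2x_2:\ d-1 .$$
The simple roots are $x_-$ and $x_2$. We have $\mathrm{Ric}=-c_0\la\cdot,\cdot\ra$ with $c_0\lesssim m$, and $h>\sqrt2\,m$. Roots are identified with vectors. Put
$$C_\gamma=\coth\gamma(x),\qquad T_\gamma=\tanh\gamma(x),\qquad w_\gamma=C_\gamma^2-1 ,$$
and use the indices $1,2,\pm$ for the roots $x_1,x_2,x_\pm$. The $K$-orbit through $x$ has volume proportional to $\delta=\prod\sinh^{m_\gamma}\gamma(x)$. Set
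$$\xi=\nabla\log\delta=\sum m_\gamma C_\gamma\gamma,\qquad M=-\nabla\xi=\sum m_\gamma w_\gamma\,\gamma\otimes\gamma .$$
A $K$-invariant vector field $Y$ normal to the orbits is determined by its restriction to the chamber. Its covariant derivative is the Euclidean one along the flat. On the $m_\gamma$ orbit directions attached to $\gamma$, it is multiplication by $C_\gamma\gamma(Y)$.

Since $2\coth2x=\coth x+\tanh x$,
$$\xi=m(C_1,C_2)+(d-1)(T_1,T_2)+dC_-(1,-1)+dC_+(1,1).$$
Both $\coth$ and $\tanh$ solve $f'=1-f^2$. So in a formula that is linear in $\xi$ and its derivatives, the second term of $\xi$ contributes like the first, with $m,C_i,w_i$ replaced by $d-1,T_i,T_i^2-1$. A tilde indicates this replacement of $C_i,w_i$. Finally put
$$D=C_2-C_1,\qquad S=C_1+C_2,\qquad P=C_1C_2-1=C_-D .$$

\subsection{The mean curvature of an invariant bubble}

The boundary of an invariant bubble meets the flat in a smooth, strictly convex curve which is invariant under the Weyl group. Let $x(s)$, $0\le s\le\ell$, be its arc in the chamber, parametrized by length from the wall $x_-=0$ to the wall $x_2=0$. The outer normal $N=(N_1,N_2)$ turns from $(1,1)/\sqrt2$ to $(1,0)$. Write $N_\pm=N_1\pm N_2$ and
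$$x'=e=(N_2,-N_1),\qquad N'=\kappa e,\qquad\kappa>0 .$$
The principal curvatures are $\kappa$ and the numbers $\kappa_\gamma=C_\gamma\gamma(N)$. Put
$$u_\gamma=\kappa_\gamma-\kappa,\qquad b=\la\xi,e\ra=(\log\delta)' .$$
On the wall $\gamma=0$ we have $u_\gamma=0$ and $\kappa'=0$. The equation of constant mean curvature is
\begin{equation}\label{cmc}
H=\kappa+\sum m_\gamma\kappa_\gamma=\kappa+\la\xi,N\ra .
\end{equation}
On invariant functions the Laplacian is $\Delta f=f''+bf'$, and the Jacobi operator is $L=\Delta+q$, where $q=\kappa^2+M(N,N)>0$.

At the point where $N$ is parallel to $\rho$, equation \eqref{cmc} gives $H>h$. We shall use the two scales
$$k=H/m>\sqrt2,\qquad\lambda=H/\sqrt m=\sqrt m\,k .$$
By \eqref{cmc}, $N_+C_1\le\kappa_1+\kappa_2\le k$.

Differentiation gives
\begin{equation}\label{first}
\begin{gathered}
\kappa'+b\kappa=M(e,N),\qquad b'=-M(e,e)-\kappa(H-\kappa)<0,\\
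\kappa_\gamma'=\gamma(e)\big(\gamma(N)-C_\gamma u_\gamma\big).
\end{gathered}
\end{equation}
Written out, the first of these equations is
\begin{equation}\label{kp}
\kappa'=m\,\Xi+(d-1)\,\tilde\Xi+d\,(N_+C_-u_--N_-C_+u_+),
\end{equation}
where
\begin{align*}
\Xi&=N_2C_1u_1-N_1C_2u_2=\kappa(N_1C_2-N_2C_1)-N_1N_2(w_2-w_1),\\
\tilde\Xi&=\kappa(N_1T_2-N_2T_1)+N_1N_2(T_1^2-T_2^2).
\end{align*}
Differentiating once more, and using $LN=MN$ and $\Delta x=\xi-HN$, we get
\begin{align}
L\kappa&=H\kappa^2-2\sum m_\gamma w_\gamma\gamma(e)^2u_\gamma,\label{sim}\\
L\kappa_-&=Hw_-N_-^2+2w_-N_+^2u_--mJ-(d-1)\tilde J,\label{simm}
\end{align}
where
$$J=C_-(w_2N_2-w_1N_1)-w_-N_-D=PSN_2+N_-D-\kappa_-(w_1+P).$$
Finally, the addition formula for $\tanh$ gives
\begin{equation}\label{add}
u_\pm=C_\pm(T_1u_1\pm T_2u_2)\pm\kappa T_1T_2,\qquad C_2u_1-C_1u_2=N_-+Du_- .
\end{equation}

\subsection{Comparison of the principal curvatures}

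\begin{Lemme}\label{pinch}
Every invariant bubble satisfies $\kappa\le\frac32\kappa_\gamma$ for all $\gamma$.
\end{Lemme}

\begin{proof}
\emph{Step 1: $\kappa\le\frac65\kappa_-$.} Suppose that $y=\max\kappa/\kappa_->\frac65$. At a maximum point $u_-<0$, so $\kappa_-'>0$. This point is interior, because the ratio equals $1$ at $s=0$ and $\kappa'(\ell)=0$. Hence, at this point,
$$\kappa'>0,\qquad L\kappa-yL\kappa_-\le0 .$$

We first claim that
\begin{equation}\label{u2}
u_2\le\frac{C_1N_-}{DS}+\frac{6T_2}{m}.
\end{equation}
We may assume $u_2>0$. Then \eqref{add} gives $u_+\ge C_+T_-u_-\ge u_-$, so the last term of \eqref{kp} is nonpositive. Thus $m\Xi+(d-1)\tilde\Xi>0$. By \eqref{add} we also have, whatever the sign of $u_2$,
\begin{equation}\label{u1}
u_1\le T_2(C_1u_2+N_-).
\end{equation}
Put $U=N_-C_2^2+N_2DS$. Then \eqref{u1} gives $C_2\Xi\le N_2C_1N_--u_2U$. From $\kappa T_2<N_2$ and $T_1-T_2=T_1T_2D$ we get $C_2\tilde\Xi\le N_-C_2+2N_2D\le2T_2U$. This proves \eqref{u2}.

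By \eqref{sim} and \eqref{simm},
\begin{equation}\label{diff}
\begin{split}
L\kappa-yL\kappa_-={}&H(\kappa^2-yw_-N_-^2)-2(d+y)w_-N_+^2u_-\\
&+mE+(d-1)\tilde E-2dw_+N_-^2u_+,
\end{split}
\end{equation}
where $E=yJ-2w_2N_1^2u_2-2w_1N_2^2u_1$. The second term is positive. The first is at least
$$H\big(\tfrac16\kappa^2+N_-^2\big)\ge\tfrac16mk\kappa^2+mC_1N_+N_-^2 .$$

We estimate $E$. Since $T_2PS=w_1+P+T_2D$,
$$yJ=(y-1)PSN_2+yN_-D+T_2(PSu_2+\kappa D).$$
Now use $\kappa D\ge N_-P$, inequality \eqref{u1}, and $2N_1^2-1=1-2N_2^2=N_+N_-$. This gives
$$E\ge(y-1)PSN_2+N_-D+T_2N_-(C_1D+w_1N_+N_-)-T_2u_2\Theta,$$
where
$$\Theta=2N_1^2w_2C_2+2N_2^2w_1C_1-PS=D\big(SD+N_+N_-(C_2S+w_1)\big).$$
Since $0\le T_2^2\Theta\le5D$, inequality \eqref{u2} yields
$$T_2u_2\Theta\le T_2N_-(C_1D+w_1N_+N_-)+C_1N_+N_-^2+30D/m .$$
Therefore
$$mE\ge m\big(\tfrac y3PN_2+N_-D\big)-mC_1N_+N_-^2-30D .$$

For the remaining terms, $\tilde J\ge-N_2C_-(T_1^2-T_2^2)\ge-2PN_2$, so that
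$$\tilde E\ge-2yPN_2-2\kappa\sech^2x_2 .$$
Also $w_+N_-^2u_+\le\kappa_-^2\kappa_+\lesssim k\kappa^2$. Finally, $N_2+N_-\ge1/\sqrt2$, $D\le P$, $\sech^2x_2\le2P$ and $N_-\le\kappa$. Hence
$$D\lesssim PN_2+N_-D,\qquad\kappa\sech^2x_2\lesssim\kappa^2+PN_2 .$$
So the right side of \eqref{diff} is at least $(\frac m6-O(1))(k\kappa^2+yPN_2+N_-D)>0$, a contradiction.

\emph{Step 2: $\min(\kappa,\kappa_-)\le\frac54\kappa_2$.} The function $f=\min(\kappa,\kappa_-)-\frac54\kappa_2$ is negative at $s=\ell$. It is enough to show that it is nondecreasing where it is positive. There $u_2\le-\kappa/5$, so $\kappa_2'<0$. If $u_-\le0$ then $\kappa_-'\ge0$. If $u_-\ge0$, then \eqref{add} gives $u_1\ge u_2$ and $u_+\le u_-+2\kappa T_1T_2$. Consequently
$$\Xi\ge\tfrac15\kappa(N_-+N_2D),\quad\tilde\Xi\ge-\kappa N_2D,\quad N_+C_-u_--N_-C_+u_+\ge-2\kappa N_-,$$
and $\kappa'\ge0$ by \eqref{kp}.

The two steps give $\gamma(N)\ge\frac23\kappa T_\gamma$ for both simple roots. This extends to all positive roots because $\tanh$ is subadditive.
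\end{proof}

Put $t=x_1(0)=x_2(0)$. Along the arc $x_1$ increases and $x_+$ decreases, so $t\le x_1\le2t$.

\begin{Lemme}\label{size}
We have $k\asymp\coth t$, $\ \kappa_\gamma\lesssim k$, and $k\sech^2x_2\lesssim\kappa\lesssim k$.
\end{Lemme}

\begin{proof}
Lemma \ref{pinch} gives $\kappa\le\frac32\kappa_2\le\frac32k$. For a simple root $\gamma$,
\begin{equation}\label{avg}
\gamma(N)=\int\kappa\,d\gamma,
\end{equation}
the integral being taken along the arc from the wall $\gamma=0$. Hence $\gamma(N)\lesssim\min(1,k\gamma(x))$ for all positive roots, and $\kappa_\gamma\lesssim k$. It follows that $H=m(\kappa_1+\kappa_2)+O(k)$. At $s=0$ this gives $k\asymp\coth t$.

It remains to bound $\kappa$ from below. Suppose first that $t\le1$, and consider a minimum point of $\kappa$. By \eqref{avg}, all $u_\gamma$ are nonnegative there, so
$$\Delta\kappa+2\sum m_\gamma w_\gamma\gamma(e)^2u_\gamma\ge0 .$$
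This also holds, as a limit, if the point is an end point. Indeed, let $m_*\in\{d,m\}$ be the total multiplicity of that wall and $r$ the distance along the arc to the end point. A term $\beta_0r^2$ with $\beta_0\ge0$ in the Taylor expansion of $\kappa$ contributes $2\beta_0(1+m_*)-\frac43\beta_0m_*\ge0$. Now \eqref{sim} gives $H\kappa\ge q\gtrsim mw_1\gtrsim mk^2$, so $\kappa\gtrsim k$.

Suppose next that $t>1$. Then $k\asymp1$, and
$$\kappa_2\ge\sqrt2-\coth1-O(1/m)\gtrsim1 .$$
Let $\omega=\sech^2x_1+\sech^2x_2$. Since $\gamma(N)\lesssim T_\gamma$, we have $|\omega'|\lesssim T_\gamma\omega$ for both simple roots, and $|\Delta\omega|\lesssim m\omega$. Consider a minimum point of $\kappa/\omega$. If it is $s=\ell$, then $\kappa=\kappa_2\gtrsim1$ there. If it is interior, then $\Delta\kappa\ge-O(m\kappa)$, and \eqref{avg} gives $w_\gamma u_\gamma\ge-O(\kappa)$ for all $\gamma$. Thus
$$\Delta\kappa+2\sum_{\gamma\ne x_2}m_\gamma w_\gamma\gamma(e)^2u_\gamma\ge-O(m\kappa).$$
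If it is $s=0$, the same inequality holds by the Taylor computation above. Now \eqref{sim} gives $w_2u_2\lesssim\kappa$, hence $\kappa\gtrsim\kappa_2\sech^2x_2\gtrsim\omega$ at the minimum point. Therefore $\kappa\gtrsim\omega$ everywhere.
\end{proof}

\subsection{Linearization of the mean curvature}

\begin{Lemme}\label{lin}
The operator $L$ is invertible on the smooth invariant functions on the boundary of an invariant bubble. The solution of $L\varphi=1$ is positive and satisfies $|\varphi'|\lesssim\kappa\varphi$.
\end{Lemme}

\begin{proof}
Let $\varphi\not\equiv0$ be invariant, with $L\varphi=\epsilon$ constant. Put
$$Y=\varphi N+\frac{\varphi'}\kappa e,\qquad F=\delta\kappa\big(M(N,Y)-\epsilon\big).$$
Using \eqref{first} we find
\begin{equation}\label{sys}
Y'=-\frac F{\delta\kappa^2}\,e,\qquad F'=-\delta\kappa\la p,Y\ra,
\end{equation}
where
$$p=-(MN)'=\sum c_\gamma\gamma(e)\gamma,\qquad c_\gamma=m_\gamma w_\gamma(2\kappa_\gamma-\kappa).$$
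As $Y$ is smooth and $\delta$ vanishes on the walls, $F(0)=F(\ell)=0$.

By Lemma \ref{pinch}, $\frac12\kappa_\gamma\le2\kappa_\gamma-\kappa\le2\kappa_\gamma$. The roots $x_1,x_2$ contribute $(c_1N_2,-c_2N_1)$ to $p$, and $c_1N_2\le4c_2N_1$. The roots $2x_1,2x_2$ behave in the same way. The roots $x_\pm$ contribute $c_-N_+(1,-1)-c_+N_-(1,1)$, and $c_+N_-\le4c_-N_+$. So the vectors $v_1=(3,-2)$ and $v_2=(1,5)$ satisfy
$$\la p,v_1\ra>0>\la p,v_2\ra\qquad\text{on }(0,\ell).$$
Moreover $\la N,v_i\ra\gtrsim1$ and $17e=\la N,v_2\ra v_1-\la N,v_1\ra v_2$.

Write $Y=y_1v_1+y_2v_2$. In the unknowns $(-y_1,y_2,F)$, the linear system \eqref{sys} has nonnegative coefficients. The same is true in the unknowns $(-y_1,y_2,-F)$ when the direction of $s$ is reversed. Suppose that $y_1y_2\le0$ at an interior point. Changing the sign of $\varphi$ if necessary, we have $y_1\le0\le y_2$ there. If $F\ge0$ at that point, then from there on $F$ is nondecreasing and not identically zero, contradicting $F(\ell)=0$. If $F\le0$, we contradict $F(0)=0$ in the same way.

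So, up to sign, $Y$ stays in the open cone spanned by $v_1$ and $v_2$. In that cone $|\la Y,e\ra|\lesssim\la Y,N\ra$, that is, $|\varphi'|\lesssim\kappa\varphi$. In particular $\varphi$ has no zero on $[0,\ell]$. Since $\epsilon\int\delta=\int q\varphi\delta$, the constant $\epsilon$ is nonzero and has the sign of $\varphi$. Thus $L$ is injective on invariant functions. Being elliptic and self-adjoint, it is invertible.
\end{proof}

\subsection{Existence and uniqueness of invariant bubbles}

\begin{proof}[Proof of Theorem \ref{T2}]
We have seen that $H>h$ is necessary. Give the set of invariant bubbles the $C^\infty$ topology. By Lemma \ref{lin} and the implicit function theorem, the mean curvature is a local homeomorphism from this set to $(h,\infty)$.

It is also proper. Let $H$ stay in a compact subset of $(h,\infty)$. Then $t$ is bounded below by Lemma \ref{size}. If $t$ were large, the part of the arc where $t/4\le x_2\le t/2$ would be long and far from both walls. On it we would have $\kappa\ge H-|\xi|\ge(H-h)/2$, which is impossible because $\int\kappa\,ds=\pi/4$. So $t$ is bounded above. By Lemmas \ref{pinch} and \ref{size}, the principal curvatures are bounded above and away from zero. Schauder estimates give compactness. The mean curvature is therefore a covering map.

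Let $H\to\infty$ and multiply the metric by $H^2$. By Lemma \ref{size}, the bubbles subconverge smoothly to $K$-invariant convex bodies in the Euclidean space $T_oX$ with mean curvature $1$. By Alexandrov's theorem, the limit is the ball of radius $n-1$ about the origin. The Jacobi fields of its boundary are the linear functions, and no nonzero one is $K$-invariant. So the implicit function theorem gives exactly one invariant bubble for each large $H$. The covering has one sheet.

As $H$ decreases at unit rate, $\partial B_H$ moves with normal speed $\varphi=L^{-1}1>0$. It shrinks to $o$ as $H\to\infty$. As $H\to h$, equation \eqref{cmc} at the point where $N$ is parallel to $\rho$ forces $t\to\infty$. By convexity $B_H$ contains the square with vertices $(\pm t,\pm t)$, so the bubbles exhaust $X$.
\end{proof}

\subsection{Derivative estimates}

Put $t_*=\frac12\min(t,1)\asymp1/k$, and split the arc into $I_1=\{x_2\ge t_*\}$ and $I_2=\{x_2\le t_*\}$. By Lemma \ref{size},
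\begin{equation}\label{arcs}
C_2\lesssim k,\ \ w_2\lesssim k\kappa\ \text{ on }I_1;\qquad C_-\lesssim k,\ \ \kappa\asymp k\ \text{ on }I_2 .
\end{equation}

\begin{Lemme}\label{wall}
We have $\sum m_\gamma w_\gamma|u_\gamma|\lesssim\lambda^2\kappa$ and $q\lesssim H\kappa$.
\end{Lemme}

\begin{proof}
Put $\hat\kappa_\gamma=\kappa_\gamma\sech^2\gamma(x)$. In $\Xi$, and in the last term of \eqref{kp}, we may replace each $u_\gamma$ by $\hat\kappa_\gamma-\kappa$, since the differences cancel.

Consider $\gamma=x_-$ on $I_1$ with $m_*=d$, or $\gamma=x_2$ on $I_2$ with $m_*=m$. We claim that
\begin{equation}\label{dk}
\frac{d\kappa}{d\gamma}=m_*C_\gamma(\hat\kappa_\gamma-\kappa)+O(\lambda^2T_\gamma\kappa).
\end{equation}
On $I_1$ this follows from \eqref{kp} and the bounds
$$N_-\lesssim kT_-,\quad D=T_-P\lesssim k^2T_-,\quad w_2-w_1=T_-PS\lesssim k^2T_-\kappa,\quad\hat\kappa_+\lesssim\kappa,$$
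where we used $P\le w_2$. On $I_2$ it follows from \eqref{kp} and the bounds
$$N_2\lesssim kT_2,\qquad C_--C_+\lesssim k^2T_2,\qquad w_--w_+\lesssim k^3T_2 .$$
We also have $d\hat\kappa_\gamma/d\gamma=(C_\gamma-T_\gamma)(\kappa-\hat\kappa_\gamma)-2T_\gamma\hat\kappa_\gamma$. By \eqref{dk}, the ratio $r=\hat\kappa_\gamma/\kappa>0$ satisfies
$$\frac{dr}{d\gamma}=(1-r)(C_\gamma-T_\gamma+m_*C_\gamma r)+r\,O(\lambda^2T_\gamma),$$
and $r=1$ on the wall. So $|1-r|$ decreases whenever it exceeds a large multiple of the increasing function $\lambda^2T_\gamma^2/m_*$. Hence $|1-r|\lesssim\lambda^2T_\gamma^2/m_*$. Since $w_\gamma u_\gamma=\kappa(1+(r-1)C_\gamma^2)$, we get $m_*w_\gamma|u_\gamma|\lesssim\lambda^2\kappa$ in these two cases.

The root $2x_2$ is controlled by the root $x_2$, because $u_{2x_2}=u_2+N_2T_2$ and $w_2N_2T_2=\hat\kappa_2\lesssim\kappa$. In all other cases $w_\gamma\lesssim k\kappa$ and $|u_\gamma|\lesssim k$. This proves the first estimate.

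If $t\le1$, then $q\lesssim mk^2\lesssim H\kappa$. If $t>1$, then $k\asymp1$, and we use $q=\kappa^2+\sum m_\gamma\kappa_\gamma\hat\kappa_\gamma$ together with $\hat\kappa_\gamma\le\kappa+w_\gamma|u_\gamma|$.
\end{proof}

\begin{Lemme}\label{slow}
We have $|\kappa'|\lesssim\lambda\kappa$ and $|q'|\lesssim\lambda^2\kappa$.
\end{Lemme}

\begin{proof}
The function $z=\kappa'/\kappa$ vanishes at both ends. By \eqref{sim} and Lemma \ref{wall}, $|z'+z^2+bz|\le\lambda_1^2$ for some $\lambda_1\asymp\lambda$. Suppose that $z$ reaches $-3\lambda_1$. At the first point where $z=-\lambda_1$ we have $z'\le0$, so $b\le2\lambda_1$. At the last point where $z=-3\lambda_1$ we have $z'\ge0$, so $b\ge\frac83\lambda_1$. This contradicts $b'<0$. Reversing the arc gives $z<3\lambda_1$. The second estimate follows from
$$q'=2\kappa\kappa'-2\sum m_\gamma w_\gamma\gamma(N)\gamma(e)u_\gamma .$$
\end{proof}

Let $L\varphi=1$, and put $\mu=1/\varphi$ and $a=-\varphi'/\varphi$. Then
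\begin{equation}\label{eqa}
|a|\lesssim\kappa,\qquad\mu'=a\mu,\qquad a'+ba=q-\mu+a^2 .
\end{equation}

\begin{Lemme}\label{lapse}
We have $\mu\lesssim H\kappa$, and $|a'|+C_\gamma|a|\lesssim\lambda\kappa$ for all $\gamma$.
\end{Lemme}

\begin{proof}
On intervals of length $O(1/\lambda)$, the function $\kappa$ changes by a bounded factor. So does $\mu$ on intervals of length $O(1/k)$. Note that $1/\lambda$ is much smaller than $t_*$. Where $x_2\ge t_*/2$, the bounds used for $I_1$ above and \eqref{first} give
\begin{equation}\label{bb}
b=dN_+C_-+O\big(\min(H,\lambda^2s)\big),\qquad|b'|\lesssim\lambda^2+s^{-2},\qquad x_-\asymp s .
\end{equation}
Average the last equation of \eqref{eqa} over an interval of length $1/\lambda$ in this region on which $s\ge1/\lambda$. This gives $\mu\lesssim H\kappa$ on the interval. The bound extends to $s\le1/\lambda$, and by \eqref{arcs} to $I_2$. Differentiating \eqref{eqa} now gives
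\begin{equation}\label{eqv}
a''+(b-2a)a'=O(\lambda^2\kappa+|ab'|).
\end{equation}
We distinguish three parts of the arc.

\emph{Points of $I_1$ with $s\ge2/\lambda$.} Within distance $1/\lambda$ of such a point, the right side of \eqref{eqv} is $O(\lambda^2\kappa)$, and $b-2a$ oscillates by $O(\lambda)$. By the mean value theorem there is, on each side and within that distance, a point where $|a'|\lesssim\lambda\kappa$. Integrate \eqref{eqv} from the left one if $b-2a\ge0$ at the given point, and from the right one otherwise. This gives $|a'|\lesssim\lambda\kappa$. Here all $C_\gamma$ are $O(\lambda)$.

\emph{Points with $s\le2/\lambda$.} At $s=2/\lambda$, the previous case together with \eqref{eqa} and \eqref{bb} gives $|q-\mu|\lesssim\lambda\kappa$. Since $|(q-\mu)'|\lesssim\lambda^2\kappa$, this holds on all of $[0,2/\lambda]$. There $-O(\lambda)\le b\le O(1/s)$. As $a(0)=0$, integrating \eqref{eqa} gives $|a|\lesssim s\lambda\kappa$, and then $|a'|\lesssim\lambda\kappa$.

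\emph{Points of $I_2$.} Here $C_1\le\frac23C_2$, so $-b\asymp m/x_2$ and $|b'|\lesssim m/x_2^2$. Integrate \eqref{eqa} back from $s=\ell$ with the integrating factor $\delta$, which vanishes there. We get
$$|a(s)|\le\sup_{[s,\ell)}\frac{|q-\mu+a^2|}{|b|}\lesssim k^2x_2 .$$
So the right side of \eqref{eqv} is $O(mk^2/x_2)$. Integrating \eqref{eqv} in the same way, with the factor $\delta\varphi^2$, gives $|a'|\lesssim k^2\lesssim\lambda\kappa$.
\end{proof}

We now regard $N,H,k,\lambda,\kappa,\mu$ as defined on $X\setminus\{o\}$, by means of the leaf through each point. Thus $\dv N=H$ and $\nabla H=-\mu N$. Near $o$ we have $H\sim(n-1)/\mathrm{dist}(o,\cdot)$. Let $\bA$ be the shape operator of the leaves, and let $\ba=\nabla_NN=ae$.

\begin{Prop}\label{est}
For every vector $\sigma$ orthogonal to $N$,
\begin{gather*}
\tfrac23\kappa|\sigma|^2\le\la\bA\sigma,\sigma\ra\lesssim k|\sigma|^2,\qquad|\la\nabla_\sigma\ba,\sigma\ra|\lesssim\lambda\kappa|\sigma|^2,\\
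|\ba|\lesssim\kappa,\qquad0<\mu\lesssim\lambda^2,\qquad|\nabla\kappa|\lesssim\lambda\kappa .
\end{gather*}
\end{Prop}

\begin{proof}
The quadratic form $\la\nabla_\sigma\ba,\sigma\ra$ has eigenvalues $a'$ and $aC_\gamma\gamma(e)$. So only the normal derivative of $\kappa$ has not been estimated. In the flat, the angle of $N$ has derivative $\kappa$ along $e$ and $a$ along $N$, and $[N,e]=-aN-\kappa e$. Hence $\partial_N\kappa=a'-a^2-\kappa^2$.
\end{proof}

\section{Stable hypersurfaces are leaves}

In this section $\Sigma$ is either a closed stable hypersurface as in Theorem \ref{T3}, or the regular part of the boundary of an isoperimetric region. Its mean curvature is denoted by $H_\Sigma$.

\subsection{Integration on $\Sigma$}

We remove from $\Sigma$ any points lying over $o$. By the area bound, the cutoff functions $\eta_i$ of Proposition \ref{gmt} still exist, and the function $H$ belongs to $L^2(\Sigma)$.

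Fix $\psi\in C_c^\infty(\Sigma)$ with $\int\psi=1$. Stability applied to $\eta_i-(\int\eta_i)\psi$ shows that $|A|\in L^2(\Sigma)$. Applied to $\eta_iu-(\int\eta_iu)\psi$, it shows that $Q(u)\ge0$ for every bounded, locally Lipschitz $u$ of mean zero with $\nabla u\in L^2$. The same cutoffs give $\int_\Sigma\dv_\Sigma W=0$ for every locally Lipschitz tangent field $W\in L^2$ with integrable divergence.

All the fields used below are bounded by a multiple of $|A|+H$, and their divergences by a multiple of $|A|^2+H^2$. So all integrations by parts are justified.

\subsection{Choice of the center}

On $\Sigma$ put
$$c=\la N,\nu\ra,\qquad\sigma=\nu-cN,\qquad Z=N-c\nu .$$
Then $\sigma$ is tangent to the leaves, $Z$ is tangent to $\Sigma$, and $|\sigma|^2=|Z|^2=1-c^2$. Define
$$\beta=\kappa/\lambda\in(0,\tfrac12),\qquad\chi=\sqrt{c^2+\beta|\sigma|^2}>0 .$$
By Proposition \ref{est}, $|\nabla\beta|\lesssim\lambda\beta$.

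\begin{Lemme}\label{center}
The center $o$ of the foliation can be chosen so that $\int_\Sigma\chi\la V,N\ra=0$ for every Killing field $V$.
\end{Lemme}

\begin{proof}
If $V(o)=0$, then $V$ is tangent to the leaves and the integral vanishes. So the integral equals $\la V(o),\Phi(o)\ra$ for a vector $\Phi(o)\in T_oX$. By dominated convergence, $\Phi$ is a continuous vector field on $X$.

Fix a point $o'$ and take $o$ far from it. Let $V$ generate the transvections along the geodesic from $o$ to $o'$. At a point $g\exp_o(x)$ of $\Sigma$, with $g\in K$ and $x$ in the closed chamber, we have $\la V,N\ra=\la V(o),gN(x)\ra$. The angle between $V(o)$ and $gx$ is small, because $\Sigma$ is bounded and the curvature is nonpositive. The angle between $x$ and $N(x)$ is at most $\pi/4$. Hence $\la V,N\ra>0$ on $\Sigma$. So $\Phi$ points inward on a large sphere about $o'$, and it has a zero.
\end{proof}

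We fix such a center. Let $\Gamma=\nabla N$, so that $\Gamma=\bA$ on $N^\perp$ and $\Gamma N=\ba$. Let $\Pi$ be the orthogonal projection onto $T\Sigma$, and let $\varrho=-\la R(N,\nu)\nu,N\ra\in[0,c_0]$. For a function $f$ on $\Sigma$ set
$$\mathcal Q(f)=\int_\Sigma|\nabla f|^2+f^2\big(|\Gamma\Pi|^2+\varrho-|A|^2\big).$$
Norms of tensors are Hilbert--Schmidt norms. Thus $|\Gamma|\lesssim\lambda$, while the operator norm of $\Gamma$ is $O(k)$.

\begin{Lemme}\label{trace}
$\mathcal Q(\chi)\ge0$.
\end{Lemme}

\begin{proof}
Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition at $o$. Normalize the Killing form so that it is the metric on $\mathfrak p=T_oX$. Take an orthogonal basis $(V_i)$ of $\mathfrak g$ adapted to the decomposition, with squares $\epsilon_i=1$ on $\mathfrak p$ and $\epsilon_i=-1$ on $\mathfrak k$. Put $Y=\chi N$. The functions $\la V_i,Y\ra$ have mean zero, and they vanish when $\epsilon_i=-1$. So $\sum\epsilon_iQ(\la V_i,Y\ra)\ge0$.

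The tensor $\sum\epsilon_iV_i\otimes V_i$ does not depend on the basis. At a point of $\Sigma$ we may therefore use the Cartan decomposition at that point. There the fields of $\mathfrak p$ have zero covariant derivative, and those of $\mathfrak k$ vanish. The latter satisfy $\sum\la\nabla_vV_i,Y\ra^2=-\la R(v,Y)Y,v\ra$. Hence
$$\sum\epsilon_i\la V_i,Y\ra^2=\chi^2,\qquad\sum\epsilon_i|\nabla\la V_i,Y\ra|^2=|\nabla\chi|^2+\chi^2\big(|\Gamma\Pi|^2-c_0+\varrho\big).$$
Since $\mathrm{Ric}(\nu,\nu)=-c_0$, the sum equals $\mathcal Q(\chi)$.
\end{proof}

\subsection{Two divergence identities}

Below, $\nabla c$ and $\nabla Z$ are intrinsic derivatives on $\Sigma$. Put
$$\theta=\la\Gamma\nu,\nu\ra,\qquad\zeta=\Pi\Gamma^t\nu,\qquad\Gamma_\Sigma=\Pi\Gamma\Pi .$$
Directly from the definitions,
\begin{equation}\label{basic}
\begin{gathered}
\nabla c=AZ+\zeta,\qquad\nabla Z=\Gamma_\Sigma-cA,\qquad\dv_\Sigma Z=H-\theta-cH_\Sigma,\\
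\Gamma\nu=\bA\sigma+c\ba,\qquad\Gamma^t\nu=\bA\sigma+\la\ba,\nu\ra N,\\
\theta=\la\bA\sigma,\sigma\ra+c\la\ba,\nu\ra,\qquad\la\zeta,Z\ra=\la\Gamma Z,\sigma\ra=\la\ba,\nu\ra-c\theta .
\end{gathered}
\end{equation}
On any Riemannian manifold,
$$\dv\nabla_YY=\tr(\nabla Y)^2+\mathrm{Ric}(Y,Y)+Y(\dv Y).$$
For $Y=N$ on $X$ this gives
\begin{equation}\label{diva}
\dv\ba=|\bA|^2-c_0-\mu .
\end{equation}
Apply it also to $Y=Z$ on $\Sigma$. We have $Z(H)=-\mu|\sigma|^2$, and the Gauss equation gives
$$\mathrm{Ric}_\Sigma(Z,Z)=-c_0|\sigma|^2+\varrho+H_\Sigma\la AZ,Z\ra-|AZ|^2 .$$
So the field $W=\nabla_ZZ+\theta Z$ satisfies
\begin{equation}\label{W}
\dv_\Sigma W=\tr(\nabla Z)^2-|AZ|^2-(c_0+\mu)|\sigma|^2+\varrho+\theta\dv_\Sigma Z-H_\Sigma\la\zeta,Z\ra .
\end{equation}

The second identity concerns $W_1=|\sigma|^2\Pi\ba+c\la\ba,\nu\ra Z$. The divergences of its two terms are
$$|\sigma|^2\big(\dv\ba-\la\nabla_\nu\ba,\nu\ra-H_\Sigma\la\ba,\nu\ra\big)-2c\la\ba,\nabla c\ra$$
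and
$$c\la\ba,\nu\ra(H-\theta-cH_\Sigma)+\la\ba,\nu\ra\la Z,\nabla c\ra+c\la\nabla_Z\ba,\nu\ra+c\la\ba,\nabla c-\zeta\ra .$$
We add them, using
\begin{gather*}
cZ-|\sigma|^2\nu=-\sigma,\qquad\la\ba,\zeta\ra=\la\bA\sigma,\ba\ra-\theta\la\ba,\nu\ra,\\
\la\nabla_\sigma\ba,\nu\ra=\la\nabla_\sigma\ba,\sigma\ra-c\la\bA\sigma,\ba\ra .
\end{gather*}
The result is
\begin{equation}\label{W1}
\begin{split}
\dv_\Sigma W_1={}&|\sigma|^2\dv\ba-(H_\Sigma-cH)\la\ba,\nu\ra\\
&-\la\nabla_\sigma\ba,\sigma\ra+\big\la\la\ba,\nu\ra Z-c\ba,\nabla c\big\ra .
\end{split}
\end{equation}

\begin{Lemme}\label{Qc}
$$\mathcal Q(c)\le\int_\Sigma-H\la\bA\sigma,\sigma\ra+4|\bA\sigma|^2-\la\nabla_\sigma\ba,\sigma\ra+3|\ba|^2|\sigma|^2+2|\ba||\nabla c| .$$
\end{Lemme}

\begin{proof}
Since $X$ is Einstein and $H_\Sigma$ is constant, the Codazzi equation gives $\dv_\Sigma A=0$. Therefore
$$\dv_\Sigma(cAZ)=|AZ|^2+\la AZ,\zeta\ra+c\tr(A\Gamma_\Sigma)-c^2|A|^2 .$$
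Together with \eqref{W} and \eqref{basic}, this gives
\begin{align*}
\dv_\Sigma(W+2cAZ)={}&|\nabla c|^2-c^2|A|^2+\tr\Gamma_\Sigma^2-|\zeta|^2-(c_0+\mu)|\sigma|^2\\
&+\varrho+\theta(H-\theta)-H_\Sigma\la\ba,\nu\ra .
\end{align*}
We subtract this from the integrand of $\mathcal Q(c)$, and insert \eqref{diva} and
\begin{gather*}
\tr\Gamma_\Sigma^2=|\bA|^2-2\la\Gamma\nu,\Gamma^t\nu\ra+\theta^2,\qquad|\zeta|^2=|\Gamma^t\nu|^2-\theta^2,\\
|\Gamma\Pi|^2=|\bA|^2+|\ba|^2-|\Gamma\nu|^2 .
\end{gather*}
We obtain
$$\mathcal Q(c)=\int_\Sigma-H\la\bA\sigma,\sigma\ra-|\sigma|^2\dv\ba+(H_\Sigma-cH)\la\ba,\nu\ra+\mathcal R,$$
where
\begin{align*}
\mathcal R={}&(2+|\sigma|^2)|\bA\sigma|^2+2c|\sigma|^2\la\bA\sigma,\ba\ra+\la\ba,\sigma\ra^2\\
&+c^2|\sigma|^2|\ba|^2-\theta^2-|\sigma|^2\varrho\ \le\ 4|\bA\sigma|^2+3|\ba|^2|\sigma|^2 .
\end{align*}
Adding the integral of \eqref{W1} finishes the proof.
\end{proof}

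\subsection{A weighted tilt estimate}

The last term in Lemma \ref{Qc} involves the unknown curvature of $\Sigma$. It is the reason for testing with $\chi$ rather than with $c$.

\begin{Lemme}\label{tilt}
$\displaystyle\int_\Sigma2|\ba||\nabla c|\le\int_\Sigma\beta|\sigma|^2\big(|A|^2+O(\lambda^2)\big)$.
\end{Lemme}

\begin{proof}
The skew part of $\nabla Z$ is that of $\Gamma_\Sigma$, so $\tr(\nabla Z)^2\ge|\nabla Z|^2-|\ba|^2|\sigma|^2$. By \eqref{basic},
$$|\theta|+|\zeta|\lesssim k|\sigma|,\qquad|\la\zeta,Z\ra|\lesssim k|\sigma|^2 .$$
Also $|\dv_\Sigma Z|\le\sqrt n\,|\nabla Z|$, $|H_\Sigma|\le\sqrt n\,|A|$ and $\sqrt n\,k\lesssim\lambda$. So \eqref{W} and the bound $|\nabla\beta|\lesssim\lambda\beta$ give
$$\dv_\Sigma(\beta W)\ge\beta\Big(|\nabla Z|^2-O\big(\lambda|\sigma||\nabla Z|+|\sigma|^2(|A|^2+\lambda^2)\big)\Big).$$
Integrating, we get
\begin{equation}\label{cacc}
\int_\Sigma\beta|\nabla Z|^2\lesssim\int_\Sigma\beta|\sigma|^2(|A|^2+\lambda^2).
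\end{equation}

From $c^2+|Z|^2=1$ we have $|c||\nabla c|\le|\sigma||\nabla Z|$. From \eqref{basic} we have $|\nabla c|\le|A|+O(k)$. Writing $|\nabla c|=(c^2+|\sigma|^2)|\nabla c|$, we find
$$|\nabla c|\le|\sigma||\nabla Z|+|\sigma|^2\big(|A|+O(k)\big).$$
Since $|\ba|\lesssim\beta\lambda$, it follows that for every $\epsilon\in(0,1)$,
$$2|\ba||\nabla c|\le\epsilon\beta\big(|\nabla Z|^2+|\sigma|^2|A|^2\big)+O\big(\epsilon^{-1}\beta\lambda^2|\sigma|^2\big).$$
Take $\epsilon$ to be a small absolute constant and apply \eqref{cacc}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{T3}]
We have $\chi^2=(1-\beta)c^2+\beta$, and so $\chi\nabla\chi=(1-\beta)c\nabla c+\frac12|\sigma|^2\nabla\beta$. The Cauchy--Schwarz inequality gives
$$|\nabla\chi|^2\le|\nabla c|^2+|\sigma|^2\frac{|\nabla\beta|^2}{4\beta}.$$
Since $|\Gamma\Pi|^2+\varrho\lesssim\lambda^2$, it follows that
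$$\mathcal Q(\chi)\le\mathcal Q(c)+\int_\Sigma\beta|\sigma|^2\big(O(\lambda^2)-|A|^2\big).$$
We insert Lemmas \ref{Qc} and \ref{tilt}. The terms in $|A|^2$ cancel, and $\beta\lambda^2=\lambda\kappa$. By Proposition \ref{est}, every remaining error term is $O(\lambda)\la\bA\sigma,\sigma\ra$. As $\lambda=H/\sqrt m$, Lemma \ref{trace} yields
$$0\le\mathcal Q(\chi)\le-\big(1-O(m^{-1/2})\big)\int_\Sigma H\la\bA\sigma,\sigma\ra .$$
The leaves are strictly convex. So for $m$ large we have $\sigma=0$, that is, $\nu=\pm N$.

Thus $\Sigma$ is locally a piece of a leaf, and the mean curvature of that leaf is $|H_\Sigma|$. Hence $\Sigma$ lies in the single sphere $\partial B_{|H_\Sigma|}$. If $\Sigma$ is closed and connected, it covers this sphere, and the covering is a diffeomorphism. If $\Sigma$ comes from an isoperimetric region, that region is bounded and has its boundary in the sphere. It is therefore $B_{|H_\Sigma|}$.
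\end{proof}

\section{Application to the isoperimetric profile}

\subsection{The isoperimetric regions}

\begin{proof}[Proof of Theorem \ref{T1}]
By Theorem \ref{T2} and Lemma \ref{lin}, the map $H\mapsto\mathrm{Vol}(B_H)$ is a decreasing diffeomorphism from $(h,\infty)$ onto $(0,\infty)$. Let $H(v)$ be its inverse. An isoperimetric region of volume $v$ exists by Proposition \ref{gmt}. By Theorem \ref{T3}, every such region is a translate of $B_{H(v)}$.
\end{proof}

In particular the profile is determined by the unique strictly convex solution of the ordinary differential equation \eqref{cmc} that meets both walls orthogonally. Up to a common constant factor, $v$ is the integral of $\delta$ over the part of the chamber enclosed by the arc, and $I_X(v)$ is the integral of $\delta$ along the arc.

\subsection{Asymptotic expansion of the profile}

\begin{proof}[Proof of Theorem \ref{T4}]
The first variation formula along the foliation gives $I_X'(v)=H(v)$. So $I_X$ is smooth and strictly concave.

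Now fix $X$ and let $\epsilon=H-h\to0$. In the rest of the proof, constants may depend on $X$. Let $\vartheta$ be the angle from $\rho$ to $N$, oriented so that $\vartheta'=\kappa$. It runs through a fixed interval containing $0$ in its interior. Equation \eqref{cmc} reads
$$\vartheta'=\epsilon+h(1-\cos\vartheta)-\la\xi-2\rho,N\ra .$$
The last bracket is positive, and it decays exponentially with the distance to the ends of the arc. So it is at most $\epsilon^2$ outside two end pieces of length $O(\log(1/\epsilon))$. Integrating $ds=d\vartheta/\vartheta'$ gives matching lower and upper bounds:
$$\ell\sim\int_{-\infty}^\infty\frac{d\vartheta}{\epsilon+h\vartheta^2/2}=\pi\sqrt{\frac2{h\epsilon}} .$$
The same equation shows that, for each $\vartheta_0>0$, the part of the arc where $|\vartheta|>\vartheta_0$ has length $o(\ell)$.

So the arc, scaled by $1/\ell$, converges to the segment of length one that is orthogonal to $\rho$ and joins the two walls. This segment lies at distance $1/\tau$ from the origin. We have $\delta\le e^{\la2\rho,x\ra}$, and the two sides are comparable away from the walls. Hence $\log v\sim h\ell/\tau$, and
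$$I_X'(v)-h=\epsilon\sim\frac{2\pi^2}{h\ell^2}\sim\frac{2\pi^2h}{\tau^2\log^2v}.$$
Integration in $v$ gives the expansion.
\end{proof}

\end{document}
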